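# The Fyodorov–Hiary–Keating limit law near the critical line, and critical chaos on the line

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the maximum of $\log|\zeta|$ on a random unit interval converges, after centering, to a randomly shifted Gumbel law on every line $\Re s=1/2+\eta$ with $\eta\to0$ and $\eta\log T\to\infty$. We also identify the low-temperature Gibbs measures. On the critical line itself, we prove that $|\zeta|^2$, suitably normalized, converges to the critical chaos measure that gives the random shift. Finally, we prove Ouimet's conjecture on overlaps in bounded and shrinking intervals. All results are unconditional.

## 1. Introduction

Let $\tau$ be uniform on $[T,2T]$, and put $L=\log T$ and $n=\log\log T$. Fyodorov, Hiary and Keating [FHK] conjectured that
$$\max_{0\le h\le1}\log|\zeta(\tfrac12+i\tau+ih)|-n+\tfrac34\log n$$
converges in law. The limit should be a Gumbel variable, shifted by a multiple of the logarithm of the mass of a critical multiplicative chaos.

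**Previous results.**

- The leading order is due to Najnudel [N] and to Arguin, Belius, Bourgade, Radziwiłł and Soundararajan [ABBRS]. Arguin, Bourgade and Radziwiłł [ABR] proved tightness.
- Saksman and Webb [SW] constructed the critical chaos of the random Euler product and conjectured that $|\zeta|$ gives rise to chaos in the same way. Harper [H] proved the upper bound $\int_0^1|\zeta(\frac12+i\tau+ih)|^2dh=O_{\mathbb P}(L/\sqrt n)$.
- Ouimet obtained Poisson–Dirichlet overlaps [O1] and a Gumbel law for the maximum [O3]. These concern *expanding* intervals, of length $2L^\theta$ with $\theta>0$, where there is no random shift. They require $n^{9/2+\varepsilon}\le\eta L\le n^{O(1)}$. Bounded intervals are left open in both papers.

**New results.** Let $(U_p)$ be independent and uniform on the unit circle, and let
$$F(z)=\prod_p(1-U_pp^{-1/2-z})^{-1},\qquad \Re z>0.$$
Throughout, $t=\log(1/\eta)$. Let $\mu$ be the limit in law of $2\eta\sqrt t\,|F(\eta+ih)|^2dh$ on $[0,1]$ as $\eta\to0$. We show below that $\mu$ exists, has finite positive mass, and is the critical chaos of [SW, Theorem 1.9].

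**Theorem A.** *There are constants $C_*>0$ and $C_\beta>0$ $(\beta>2)$ such that the following hold whenever $\eta=\eta(T)\to0$ and $\eta\log T\to\infty$.*

*(i) For every real $x$,*
$$\mathbb P\Big(\max_{0\le h\le 1}\log|\zeta(\tfrac12+\eta+i\tau+ih)|\le t-\tfrac34\log t+x\Big)\to\mathbb E\exp\big(-C_*e^{-2x}\mu[0,1]\big).$$

*(ii) For $\beta>2$, the measure $\eta^{\beta-1}t^{3\beta/4}|\zeta(\frac12+\eta+i\tau+ih)|^\beta dh$ on $[0,1]$ converges in law to the random measure with Laplace functional $f\mapsto\mathbb E\exp(-C_\beta\int f^{2/\beta}d\mu)$.*

Given $\mu$, the limit in (ii) is a $(2/\beta)$-stable random measure. The normalized Gibbs measure therefore converges to $\sum_i\xi_i\delta_{h_i}$. Here $(\xi_i)$ is Poisson–Dirichlet with parameter $2/\beta$, and the $h_i$ are independent samples from $\mu/\mu[0,1]$.

**Theorem B.** *On the critical line, as random measures on $[0,1]$,*
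$$\frac{\sqrt{\log\log T}}{\log T}\,|\zeta(\tfrac12+i\tau+ih)|^2\,dh\longrightarrow\mu\quad\text{in law}.$$

**Theorem C.** *Conjecture 2.7 of [O1] is true. That is, in the parameter range of [O1], its two-overlap law, Ghirlanda–Guerra identities and joint overlap law hold on $[-L^\theta,L^\theta]$ for all $-1<\theta\le0$ and $\beta>0$.*

In Theorem A, $\eta$ may exceed the mean spacing of the zeros by an arbitrarily slowly growing factor. We do not prove convergence of the maximum at $\eta=0$, where the constant is expected to depend on the local statistics of the zeros. Work of Harper, Saksman and Webb on powers of $|\zeta|$ and real chaos was announced in a 2020 Oxford seminar by Webb. I know of no written account, and it may overlap with Theorem B.

**Method.** For Theorem A we reveal the primes scale by scale, keeping only the most promising intervals. Each transition probability of this procedure has a sharp majorant that is a short trigonometric polynomial. This couples the high points of $\zeta$ with those of $F$. Letting the degree decrease with the scale is an idea familiar from Harper's moment bounds and from [ABR].

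For Theorems B and C we approximate the reciprocal of a partition function $Z$ by a polynomial $q$, and transfer the relation $Zq\approx1$ from the model to the primes. This is in the spirit of the Bazzi–Razborov theorem on bounded independence.

## 2. Conventions

We use two laws. Under $\mathbb P_{\rm H}$, the $U_p$ and $F$ are as above. Under $\mathbb P_{\rm ar}$, we put $U_p=p^{-i\tau}$ and $F(z)=\zeta(\frac12+z+i\tau)$. By approximation in total variation, we may assume that $\tau/T$ has a fixed smooth density supported in $[1,2]$. Put
$$S_j(z)=-\sum_{\log p\le2^j}\log(1-U_pp^{-1/2-z}),\qquad m(s)=s-\tfrac34\log(1+s).$$
Other letters are local to each section.

Extend $U$ completely multiplicatively. A *polynomial* is a finite sum $P=\sum_{(a,b)=1}c_{a,b}U_a\overline{U_b}$. Its *height* is the largest $a$ or $b$ that occurs. Heights are submultiplicative. If $P$ has height at most $Y\le\sqrt T$, then
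$$|\mathbb E_{\rm ar}P-\mathbb E_{\rm H}P|\ll Y^2T^{-1}\|P\|_{2,\rm H},\qquad \|P\|_{2,\rm ar}\ll\|P\|_{2,\rm H}.\tag{2.1}$$
The first bound follows by termwise integration. The second is the Montgomery–Vaughan inequality for $Y^{-2}$-spaced frequencies. If $P\ge0$, then $|c_{a,b}|\le\mathbb E_{\rm H}P$, so
$$\mathbb E_{\rm ar}P=(1+O(Y^3/T))\,\mathbb E_{\rm H}P,\qquad \sum|c_{a,b}|\le Y^2\,\mathbb E_{\rm H}P.\tag{2.2}$$

We often use Hoeffding's lemma in the following form. Under $\mathbb P_{\rm H}$, a sum of centered functions of the individual $U_p$, each $O(p^{-1/2})$, is subgaussian with parameter $O(\sum1/p)$.

## 3. The random Euler product

For a field $X$ on $[0,1]$, define the measures
$$N_t=2\sqrt t\,e^{2X-t}dh,\qquad Z_{\beta,t}=e^{t+\beta(X-m(t))}dh.$$
Let $k$ be a smooth, compactly supported covariance function, nonincreasing on $[0,\infty)$, with $k(0)=1$. Let $X^k_t$ be the centered Gaussian field with covariance $\frac12\int_1^{e^t}k(u(h-h'))\,du/u$ and independent increments in $t$. We use two published results for $X=X^k_t$.

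- [DRSV] $N_t$ converges in probability to a measure of finite positive mass.
- [MRV, Theorem 2.2, combined with DRSV] For each $\beta>2$ there is $C>0$ such that, for positive smooth (hence positive continuous) $f$,
$$\lim_{t\to\infty}\mathbb Ee^{-Z_{\beta,t}(f)}=\lim_{t\to\infty}\mathbb Ee^{-CN_t(f^{2/\beta})}.\tag{3.1}$$

Let $\mathsf W$ be a standard complex Brownian motion. Put $g(v)=(1-e^{-2v})/v$ and $G_j(z)=\int_0^{2^j}e^{-zv}\sqrt{g(v)}\,d\mathsf W(v)$. The next lemma is a variant of the coupling in [SW].

**Lemma 3.1.** *The Haar phases can be coupled with $\mathsf W$ so that, almost surely, $S_j-G_j$ converges uniformly on $[0,1]+i[-2,2]$.*

*Proof.* Cut $(2^{j-1},2^j]$ into $2^{5j}$ equal intervals $I$. By the prime number theorem and Lindeberg's replacement method, the Wasserstein-1 distance between $\sum_{\log p\in I}U_p/\sqrt p$ and $\int_I\sqrt g\,d\mathsf W$ is $O(\exp(-c2^{j/2}))$. Couple these optimally, independently for different $I$.

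Let $-2^{-j-2}\le\Re z\le2$ and $|\Im z|\le3$. Then $e^{-zv}$ is bounded and varies by $O(2^{-4j})$ on each $I$. Freezing it on each $I$, and dropping the higher prime powers, costs $O(2^{-4j})$ in $L^2$ by orthogonality. So the $j$th increment of $S_j-G_j$ has $L^1$ norm $O(2^{-4j})$ at each such $z$. By the sub-mean-value inequality, its supremum on the stated rectangle has mean $O(2^{-2j})$. This is summable. ∎

**Lemma 3.2.** *Fix $\lambda>2$ and work under $\mathbb P_{\rm H}$.*

*(a) Let $I$ run over the dyadic subintervals of $[0,1]$ of length $2^{-j}$, and put*
$$\mathcal W_j=\sum_I\ \sup\{e^{\lambda(\Re S_j(z)-m(j\log2))}:\Re z\ge0,\ \operatorname{dist}(z,iI)\le2^{-j}\}.$$
*Then $\mathcal W_j\le\Xi\,\mathcal W_j'$, where $\Xi$ is one almost surely finite variable and $\sup_j\mathbb E(\mathcal W'_j)^c<\infty$ for some $c>0$.*

*(b) The area integrals $\eta^{-2}\iint_{[\eta/4,2\eta]+i[-1,2]}e^{\lambda(\Re S_j-m(t))}$ form a tight family over $\eta\le\frac12$ and $1/\eta\le2^j\le\infty$.*

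*Proof.* Let $Z_t=Z_{\lambda,t}(1)$ for a fixed field $X^k$. This family is tight by (3.1). By scaling and the compact support of $k$, $Z_{t+s}$ dominates $e^{\lambda(\min X^k_s-s)}$ times the maximum of $\gg e^s$ independent copies of $Z_t$. For $s\ge1$ we have $\min X^k_s\ge-Cs$ with probability at least $3/4$. Tightness of $Z_{t+s}$ therefore forces $\mathbb P(Z_t>e^{C's})\ll e^{-s}$, uniformly in $t$. Hence $\sup_t\mathbb EZ_t^c<\infty$ for some $c\in(0,1)$.

Take either $\rho=2^{-j}$ and $|\Re z|\le2\rho$, or $\rho=\eta$ and the range in (b). In both cases $\Re G_j$ has covariance $-\frac12\log\max(\rho,|\Im(z-z')|)+O(1)$ at distances at most $1$. So does $X^k_{\log(1/\rho)}(\Im z)$. Kahane's convexity inequality, applied to $x^c$ on pieces of unit height, bounds the $c$th moment of $\rho^{-2}\iint e^{\lambda(\Re G_j-m(\log(1/\rho)))}$ uniformly. Now apply Lemma 3.1 and, for (a), the subharmonicity of $e^{\lambda\Re G_j}$. ∎

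**Proposition 3.3.** *The measure $\mu$ exists and has finite positive mass. Both conclusions of Theorem A hold for $F(\eta+ih)$ under $\mathbb P_{\rm H}$ as $\eta\to0$.*

*Proof.* **The Gaussian field.** Let $X=\Re G_\infty(\eta+i\,\cdot)$. Its covariance at distance $h$ is
$$\tfrac14\log\frac{(2+2\eta)^2+h^2}{4\eta^2+h^2}=\tfrac12\int_1^{e^t}k_0(uh)\frac{du}u+O(\eta),\qquad k_0(x)=\frac4{4+x^2}.$$
Put $k_\delta(x)=k_0(x)k(\delta x)$, which is an admissible kernel for $\delta>0$. The covariances of $X$ and $X_t^{k_\delta}$ differ by at most $\varepsilon_\delta+O(\eta)$, where $\varepsilon_\delta=\int_0^\infty|k_0-k_\delta|\,dx/x\to0$.

By Gaussian interpolation, the two values of $\mathbb E\exp(-\int fe^{\beta X})$ differ by $O_\beta(\varepsilon_\delta+\eta)$, uniformly in $f>0$. Indeed, $y\mapsto\exp(-e^y)$ has bounded first and second derivatives. Consequently the limits
$$\Lambda(f)=\lim\mathbb Ee^{-N_t(f)},\qquad\Lambda_\beta(f)=\lim\mathbb Ee^{-Z_{\beta,t}(f)}$$
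exist for $X$. They satisfy $\Lambda_\beta(f)=\Lambda(C^{(\delta)}f^{2/\beta})+O(\varepsilon_\delta)$, where $C^{(\delta)}$ is the constant in (3.1) for $k_\delta$.

On constants $f$, both functionals are uniform limits of Laplace transforms of finite positive variables. So both decrease continuously from $1$ to $0$. This confines $C^{(\delta)}$ to a compact subset of $(0,\infty)$ as $\delta\to0$. Any limit point $C_\beta$ gives (3.1) for $X$.

**Random weights.** We claim that both limits in (3.1) exist and agree after a weight $Y\in L^1$ is inserted. For $Y=\exp(\Re\int\psi\,d\mathsf W)$ with $\psi\in C_c(0,\infty)$, the Cameron–Martin formula shifts $X$ by a deterministic function. This function converges uniformly to a continuous $\phi$, so the effect is to replace $f$ by $fe^{\beta\phi}$ on both sides. Such weights span a dense subspace of $L^1(\sigma(\mathsf W))$. Conditioning on $\mathsf W$ gives the claim for all $Y$.

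It follows that (3.1) holds for random $f$ taking countably many values. By uniform approximation of $\log f$, it holds for every random positive continuous $f$. By Lemma 3.1, $\log|F(\eta+i\,\cdot)|-X$ converges uniformly to a random continuous function. So (3.1) holds for $\log|F(\eta+i\,\cdot)|$, and $\log N_t(1)$ is tight for this field. This gives $\mu$ and (ii).

**The maximum.** Let $M=\max_h\log|F(\eta+ih)|-m(t)$ and $Z_\beta=Z_{\beta,t}(1)$. For $\beta>3$,
$$Z_\beta\le e^{(\beta-3)M}Z_3.\tag{3.2}$$
In particular, $M$ is tight from below.

By Lemma 3.2(b) and Cauchy's estimates, the suprema of $e^{-m(t)}|F|$ and $\eta e^{-m(t)}|F'|$ on $\eta+i[0,1]$ are tight. So $M$ is tight. Moreover, with probability at least $1-\varepsilon$, the function $\log|F|$ is within $\varepsilon$ of its maximum on an interval of length $c_\varepsilon\eta$. On that event $Z_\beta\ge c_\varepsilon e^{\beta(M-\varepsilon)}$.

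Together with (3.2), this shows that $M-\beta^{-1}\log Z_\beta\to0$ in probability as $\eta\to0$ and then $\beta\to\infty$. By (ii),
$$\mathbb E\exp(-e^{-\beta x}Z_\beta)\to\Phi(C_\beta e^{-2x}),\qquad\Phi(u)=\mathbb Ee^{-u\mu[0,1]}.$$
Thus, for each $\varepsilon>0$ and all large $\beta$, every limit point of $\mathbb P(M\le x)$ lies between $\Phi(C_\beta e^{-2x+\varepsilon})-\varepsilon$ and $\Phi(C_\beta e^{-2x-\varepsilon})+\varepsilon$. Tightness of $M$ confines $C_\beta$ to a compact subset of $(0,\infty)$ as $\beta\to\infty$. Any limit point $C_*$ gives (i). ∎

## 4. Twisted moments

In Sections 4 and 5 we assume $\eta\to0$ and $\omega:=\eta L\to\infty$. Let $\zeta_j$ be $\zeta$ with the Euler factors at $\log p\le2^j$ removed. Mertens' estimates give
$$\zeta_j(1+u)\ll_V(2^j|u|)^{-1}\qquad(|u|\le4\eta,\ 2^j\le V/\eta).\tag{4.1}$$
We also have
$$\mathbb E_{\rm H}|F(z)e^{-S_j(z)}|^4=\zeta_j(1+2\Re z)^4/\zeta_j(2+4\Re z).\tag{4.2}$$

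**Lemma 4.1.** *Fix $V$ and let $2^j\le V/\eta$. Let $Q\ge0$ be a polynomial in the $U_p$ with $\log p\le2^j$, of height at most $e^{V/\eta}$. For $\eta/2\le\Re z\le3\eta/2$ and $|\Im z|\le2$, the following hold up to additive errors $O_V(e^{-1/\eta}\mathbb E_{\rm H}Q)$:*
$$\mathbb E_{\rm ar}[F(z)Q]=\mathbb E_{\rm H}[F(z)Q],$$
$$\mathbb E_{\rm ar}[|F(z)|^4Q]=\mathbb E_{\rm H}[|F(z)|^4Q]+O_V\Big(\frac{\omega^2e^{-\omega}}{(\eta2^j)^4}\sup_{|z'-z|\le4\eta}\mathbb E_{\rm H}[e^{4\Re S_j(z')}Q]\Big).$$

*Proof.* After translating $\tau$ and rotating the $U_p$, we may take $z$ real. The height of $Q$ is $T^{o(1)}$. The first formula follows by termwise integration from $F(z)=\sum_{l\le T}U_ll^{-1/2-z}+O(T^{-1/2})$ and (2.2).

For the second, suppose first that $\eta>L^{-1/3}$. Put $y=T^{1/10}$ and $D=\sum_{l\le yL^2}U_ll^{-1/2-z}e^{-l/y}$. Write $D$, up to a negligible error, as $\frac1{2\pi i}\int F(z+w)\Gamma(w)y^wdw$, and shift the contour to $\Re w=-z/2$. The classical fourth moment bound and its Haar analogue give $\|F(z)-D\|_4\ll L^{O(1)}T^{-\eta/40}$ under both laws. Apply (2.2) to $Q$ and to $|D|^4Q$. Since $\eta L\ge L^{2/3}$ and $1/\eta\le L^{1/3}$, the formula follows.

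Now suppose that $\eta\le L^{-1/3}$. Write $\bar F(\alpha)=\overline{F(\bar\alpha)}$, and similarly for $S_j$. The theorem of Hughes and Young [HY, Theorem 1.1], summed over the monomials of $Q$, says that for shifts $\alpha_i\ll1/L$,
$$\mathbb E_{\rm ar}[F(\alpha_1)F(\alpha_2)\bar F(\alpha_3)\bar F(\alpha_4)Q]=\sum_{\alpha'}\mathbb E\big[(\tau/2\pi)^{-\frac12\sum(\alpha_i-\alpha_i')}\big]\mathcal M(\alpha')+O(T^{-1/5}\mathbb E_{\rm H}Q),$$
where
$$\mathcal M(\alpha)=\frac{\prod_{i\le2<l}\zeta_j(1+\alpha_i+\alpha_l)}{\zeta_j(2+\sum\alpha_i)}\ \mathbb E_{\rm H}\big[e^{S_j(\alpha_1)+S_j(\alpha_2)+\bar S_j(\alpha_3)+\bar S_j(\alpha_4)}Q\big].$$
The six tuples $\alpha'$ arise from zero, one or two disjoint swaps $(\alpha_i,\alpha_l)\mapsto(-\alpha_l,-\alpha_i)$ with $i\le2<l$. The poles of the six terms cancel.

We extend the range of shifts. For a single monomial $U_a\overline{U_b}$ of $Q$, the error at $\alpha=(u,u,u,u)$ is holomorphic in $|u|\le L^{-1/6}$. It is $O(T^{-1/5})$ on $|u|=1/L$.

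On $|u|=L^{-1/6}$ both sides are at most $T^{o(1)}$. For the left side, use the fourth moment bound. For the right side, use Cauchy's formula on $|\alpha_i-u|=i/L$, noting that only primes dividing $ab$ alter the Euler factors. By the three circles theorem, the error is at most $T^{-1/25+o(1)}$ for $|u|\le2L^{-1/3}$. This is acceptable by (2.2).

Evaluate the main term at $u=z$ by averaging over $|\alpha_i-z|=i/L$. The unswapped term is holomorphic there and gives $\mathbb E_{\rm H}[|F(z)|^4Q]$. In each other term, the power of $\tau$ is $O(e^{-\omega})$, the zeta factors are $O(\omega^2(\eta2^j)^{-4})$ by (4.1), and $|\alpha_i'-z|\le4\eta$. Hölder's inequality finishes the proof. ∎

## 5. Proof of Theorem A

### 5.1. Recording one block of primes

**Lemma 5.1.** *Fix $V$, and let $B$ be an integer, large in terms of $V$. Let $\eta/V\le\rho\le1$. Let $\mathcal P$ be a set of primes with $\log p\le1/\rho$ and $\sum_{\mathcal P}1/p\le V$, and put $Y(z)=-\sum_{\mathcal P}\log(1-U_pp^{-1/2-z})$. Let $\mathcal A\subset\{\Re z\ge0\}$ be a Borel set covered by $B$ discs of radius $\rho$. Let $Y^*$ be the supremum of $|Y|$ on the $4\eta$-neighbourhood of $\mathcal A$.*

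*There are finitely many step functions $x:\mathcal A\to\mathbb C$ with $|x|\le2B$, functions $\kappa_x\ge0$ of $(U_p)_{p\in\mathcal P}$ with $\sum\kappa_x\le1$, and polynomials in these variables*
$$P_x\ge\kappa_x,\qquad P_\dagger\ge1-\sum_x\kappa_x,$$
*of height at most $\exp(B^{40}/\rho)$, with the following properties.*

1. *If $\kappa_x>0$, then $Y^*\le2B$, and $|Y(z')-x(z)|\le1/B$ whenever $z\in\mathcal A$ and $|z'-z|\le\rho B^{-3}$.*
2. *$\mathbb E_{\rm H}P_\dagger\ll_V1/B$.*
3. *The numbers $e_x=\mathbb E_{\rm H}[(P_x-\kappa_x)e^{8B+4Y^*}]$ satisfy $\sum e_x\le1/B$.*

*Proof.* Let $\Omega_i$ be the $(4\eta+i\rho/20)$-neighbourhood of $\mathcal A$, for $i=1,2$. Let $Y^\circ$ be $Y$ with each logarithmic series truncated at degree $B$. On $\Omega_2$ we have $|Y-Y^\circ|\ll2^{-B/4}$, and $Y^\circ(z)$ is subgaussian with parameter $O_V(1)$. The area of $\Omega_2$ is $O_V(B\rho^2)$. Subharmonicity gives
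$$\mathbb E_{\rm H}\sup_{\Omega_1}e^{c|Y^\circ|^2}\ll B.\tag{5.1}$$
It also shows that the event $\mathcal G=\{\sup_{\Omega_1}|Y^\circ|\le B\}$ satisfies
$$1_{\mathcal G^c}\le P_0:=C(B\rho)^{-2}\iint_{\Omega_2}|Y^\circ|^2,\qquad\mathbb E_{\rm H}P_0\ll1/B.$$

Partition $\mathcal A$ into $O(B^7)$ pieces of diameter at most $\rho B^{-3}$, and choose a point in each. Let $y\in\mathbb R^M$, with $M\le B^8$, list the real and imaginary parts of $Y^\circ$ at these points. With $q=B^{10}$, round the coordinates independently at random to
$$x_i=B^2\Big(\frac2q\operatorname{Bin}\Big(q,\frac{1+\sin(y_i/B^2)}2\Big)-1\Big).$$
The outcome defines a step function $x$. Call its probability $\varphi_x(y)$.

If $|y_i|\le B$, the bias is at most $1/(6B)$. By Hoeffding's inequality, $|x_i-y_i|\le1/(3B)$ except with probability $2e^{-B^4/72}$. Put $\kappa_x=\varphi_x(y)$ when $\mathcal G$ holds and all these inequalities hold, and $\kappa_x=0$ otherwise. Retain only outcomes with $|x|\le2B$. On $\mathcal G$ the derivative of $Y^\circ$ is $O(B/\rho)$ near $\mathcal A$, which gives property 1. Also $1-\sum\kappa_x\le1_{\mathcal G^c}+e^{-B^2}$, so $P_\dagger=P_0+e^{-B^2}$ gives property 2.

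The function $s\mapsto\varphi_x(sy)$ is bounded by $1$ on $\mathbb R$ and has exponential type at most $q|y|_1$. Let $D=B^{37}$. By Bernstein's inequality, the Taylor polynomial $\mathcal T_x$ of $\varphi_x$ of degree $2D-1$ satisfies
$$|\varphi_x(y)-\mathcal T_x(y)|\le\mathcal R(y):=(q^2M|y|_2^2)^D/(2D)!.$$
Put $P_x=\mathcal T_x+\mathcal R$. Its height is at most $\exp(2DB/\rho)$. Subgaussian moment bounds give $\|\mathcal R\|_{2,\rm H}\le(Cq^2M^2/D)^D\le e^{-D}$. There are at most $e^{B^9}$ outcomes, so by (5.1)
$$\Big\|\sum_x(P_x-\kappa_x)\Big\|_{2,\rm H}\le2e^{B^9-D}+\|1_{\mathcal G^c}\|_{2,\rm H}+e^{-B^2}\ll e^{-cB^2}.$$
Cauchy–Schwarz and (5.1) give property 3. ∎

Write $p_x=\mathbb E_{\rm H}\kappa_x$ and $w_x=p_x+e_x$. Then $\mathbb E_{\rm H}P_x\le w_x$ and $\sum w_x\le1+1/B$. For $z\in\mathcal A$ and $|z'-z|\le4\eta$, the decomposition $P_x=\kappa_x+(P_x-\kappa_x)$ gives
$$\mathbb E_{\rm H}\big[P_x|e^{Y(z')-x(z)}|^4\big]\le\begin{cases}e^{4/B}w_x&\text{if }|z'-z|\le\rho B^{-3},\\ e^{16B}w_x&\text{always},\end{cases}\tag{5.2}$$
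$$\big|\mathbb E_{\rm H}[P_xe^{Y(z)-x(z)}]-p_x\big|\le2p_x/B+e_x.\tag{5.3}$$

### 5.2. The coupling

Fix $0<a\le10^{-4}$ and put $\lambda=2+2a$. For $u$ on $[0,1]$, let
$$\|u\|=\sup|u|+\Big(\eta^{-1}\int_0^1|u|^\lambda\Big)^{1/\lambda}.$$

**Proposition 5.2.** *The laws of $h\mapsto e^{-m(t)}F(\eta+ih)$ under $\mathbb P_{\rm ar}$ and $\mathbb P_{\rm H}$ can be coupled so that the norm of the difference tends to $0$ in probability.*

This norm controls the maximum and all $L^\beta(dh/\eta)$ norms with $\beta\ge\lambda$. Since $a$ may be arbitrarily small, Propositions 3.3 and 5.2 prove Theorem A.

*Proof.* Let $R$ be large. We let $T\to\infty$ and then $R\to\infty$. Implied constants may depend on $a$, but not on $R$ unless indicated. For $A\subset[0,1]$, let $A^+$ be the $\eta/2$-neighbourhood of $\eta+iA$. For holomorphic $\phi$, the sub-mean-value inequality gives
$$\|1_A\,\phi(\eta+i\,\cdot)\|^\lambda\ll\eta^{-2}\iint_{A^+}|\phi|^\lambda.\tag{5.4}$$

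**Step 1: the exploration.** Put $r_j=t-j\log2$, and let $J$ be the last index with $r_J\ge R$. For $j\le J$, put $B_j=\lceil e^{r_j/100}\rceil$. Start with $A_0=[0,1]$.

At stage $j\le J$, the set $A_j$ is a union of at most $B_j$ dyadic intervals of length $2^{-j}$. Apply Lemma 5.1 to $Y=S_j-S_{j-1}$, with $\rho=2^{-j}$, $B=B_j$ and $\mathcal A=A_j^+$. Using auxiliary randomness, output $x_j=x$ with probability $\kappa_x(U)$. With the remaining probability, *fail* and stop.

Put $s_j=x_0+\dots+x_j$. Give each interval $I$ of $A_j$ the score $\sigma(I)=\sup_{I^+}\Re s_j$. Keep the $\lfloor B_j/4\rfloor$ highest-scoring intervals (all of them, if there are fewer), breaking ties by position. *Discard* the rest. The halves of the kept intervals form $A_{j+1}$.

For the last stage, let $J^*$ be least with $2^{J^*}\ge R/\eta$. Apply Lemma 5.1 to $S_{J^*}-S_J$ on $A_{J+1}^+$, with $\rho=2^{-J^*}$. Here $V$ and the number of discs needed are $O_R(1)$. Choose $B_{J+1}\ge R$, depending only on $R$, so large that the lemma applies and $\mathbb E_{\rm H}P_\dagger\le1/R$.

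We have $\sum_j1/B_j\ll1/R$, and $4\eta\le2^{-j}B_j^{-3}$ for $j\le J$. Also $|s_j|\ll_R\eta^{-1/100}$. Hence the additive errors of Lemma 4.1 remain negligible after multiplication by $e^{4|s_j|}$.

**Step 2: the two explorations have nearly the same law.** For a path $\pi=(x_0,\dots,x_j)$, let $\kappa_\pi,P_\pi,p_\pi,w_\pi$ be the products of the corresponding quantities along it. Under either law, $\pi$ has probability $\mathbb E\kappa_\pi$. The logarithm of the height of $P_\pi$ is
$$\ll\eta^{-1}\sum_{i\le J}e^{-0.6r_i}+O_R(1/\eta)=O_R(1/\eta)=o(L).$$
The factors of $P_\pi$ involve disjoint sets of primes. By (2.2), uniformly in $\pi$ and under either law,
$$\mathbb E\kappa_\pi\le\mathbb EP_\pi\le(1+o(1))w_\pi.\tag{5.5}$$

The sum of $w_\pi$ over paths of a given length is at most $\prod(1+1/B_i)=1+O(1/R)$. Applying (2.2) also to $P_\pi P_\dagger$ shows that the total probability of failure is $O(1/R)$ under either law.

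So both laws on complete paths have mass $1-O(1/R)$, and both are dominated by one measure of mass $1+O(1/R)$. They are therefore within $O(1/R)$ in total variation, and
$$\sum_{\pi\text{ complete}}(w_\pi-p_\pi)\ll1/R.\tag{5.6}$$

Call a complete path *good* if
$$\sum_{I\text{ in }A_j}e^{(2+a)(\sigma(I)-m(j\log2))}\le e^{a^2r_j}\quad\text{for every }j\le J,\tag{5.7}$$
and
$$\eta^{-2}\iint_{A_{J+1}^+}e^{\lambda(\Re s_{J+1}-m(t))}\le\sqrt R.\tag{5.8}$$
The recorded sums $s_j$ approximate the true sums within $O(1/R)$. By Lemma 3.2 and a union bound over $j$, the path is good with probability $1-o_{R\to\infty}(1)$ under $\mathbb P_{\rm H}$. The same then holds under $\mathbb P_{\rm ar}$.

**Step 3: discarded intervals are negligible.** Fix a path $\pi$ up to stage $j\le J$ and an interval $I$ discarded at that stage. Write $r=r_j$, and let $j'$ be the last index with $r_{j'}\ge a^2r$. Let $D$ be $S_{j'}-S_j$ with each logarithmic series truncated at degree $\lceil r\rceil$. Let $\mathcal B$ be the event $\sup_{I^+}|D|>r^2$.

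By subharmonicity, $1_{\mathcal B}$ is at most $C\eta^{-2}\iint|D/r^2|^{2\lceil r\rceil}$, integrated over the $\eta/4$-neighbourhood of $I^+$. This polynomial has Haar mean $\ll e^r(C/r^2)^r\ll e^{-r}$. It has height $e^{O(1/\eta)}$, as do the polynomials $Q_b$ below, because $r^42^{j'}\ll1/\eta$. By (2.2), $\mathbb E[\kappa_\pi1_{\mathcal B}]\ll w_\pi e^{-r}$ under either law. So the probability that $\mathcal B$ occurs for some discarded interval is $\ll\sum B_je^{-r_j}\ll1/R$.

We claim that, under either law and for $z\in I^+$,
$$\mathbb E[\kappa_\pi1_{\mathcal B^c}|F(z)|^\lambda]\ll w_\pi\exp\big(\lambda\sigma(I)+\lambda^2r/4+4a^2r\big).\tag{5.9}$$
Put $\Delta=\Re D(z)$ and $f=F(z)e^{-s_j(z)}$. For $b\in\{\lambda,\lambda-4\}$, let
$$Q_b=\Big(\sum_{l\le r^3}\frac{(b\Delta/2)^l}{l!}\Big)^2.$$
We always have $Q_b\le e^{|b\Delta|}$, and $Q_b\asymp e^{b\Delta}$ when $|\Delta|\le r^2$. Apply $u^\lambda\le1+u^4$ to $u=|f|e^{-\Delta}$. This gives
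$$\kappa_\pi1_{\mathcal B^c}|f|^\lambda\ll P_\pi Q_\lambda+P_\pi Q_{\lambda-4}|f|^4.\tag{5.10}$$

For $|z'-z|\le4\eta$, independence gives
$$\mathbb E_{\rm H}\big[Q_be^{(\lambda-b)\Re(S_{j'}-S_j)(z')}\big]\ll\exp\Big(\sum_{2^j<\log p\le2^{j'}}\frac{|bp^{-z}+(\lambda-b)p^{-z'}|^2}{4p}\Big)\ll e^{\lambda^2r/4}.\tag{5.11}$$
Here the event $|\Delta|>r^2$ contributes $O(e^{Cr-cr^3})$ by Cauchy–Schwarz, and each numerator is $\lambda^2+O(\eta\log p)$.

Apply (2.2) to the first term of (5.10), and Lemma 4.1 with index $j'$ to the second. By (4.1) and (4.2), the primes beyond $j'$ cost $O((\eta2^{j'})^{-4})=O(e^{4a^2r})$. The primes up to $j$ cost $O(w_\pi)$, by the first case of (5.2). Together with (5.11), this proves (5.9).

Each discarded score is at most $\lfloor B_j/4\rfloor$ other scores. So (5.7) implies
$$\sum_{I\text{ discarded at }j}e^{\lambda(\sigma(I)-m(j\log2))}\ll e^{a^2r}\big(e^{a^2r}/B_j\big)^{a/(2+a)}\ll e^{2a^2r-ar/300}.$$
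The area of $I^+$ is $O(\eta^2e^r)$. Moreover, $m(t)-m(j\log2)\ge r-\log(1+r)$ and $1-\lambda+\lambda^2/4=a^2$. Restrict to good paths on which no event $\mathcal B$ occurs. By (5.9), the expectation of
$$e^{-\lambda m(t)}\eta^{-2}\sum_{I\text{ discarded}}\iint_{I^+}|F|^\lambda$$
on this event is
$$\ll\sum_{j\le J}(1+r_j)^3e^{7a^2r_j-ar_j/300}\ll e^{-aR/500}.\tag{5.12}$$

**Step 4: on the surviving intervals, $F$ is close to its record.** Fix a complete path $\pi$, put $s=s_{J+1}$, and let $z\in A_{J+1}^+$ and $f=F(z)e^{-s(z)}$. We have
$$|f-1|^\lambda\ll(|f|^2-1)^2+2|f-1|^2=|f|^4-4\Re f+3.$$

Apply Lemma 4.1 with index $J^*$ and $Q=P_\pi$. By (5.2), its errors contribute $o(w_\pi)$. The factor (4.2) is $1+O(e^{-R})$. Hence, under either law,
$$\mathbb E[P_\pi|f|^4]\le(1+O(1/R))w_\pi.$$
Multiplying the estimates (5.3) along the path gives
$$|\mathbb E[P_\pi f]-p_\pi|\le(1+O(1/R))w_\pi-p_\pi.$$
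Together with (5.5), these show that
$$\mathbb E[\kappa_\pi|f-1|^\lambda]\ll w_\pi-p_\pi+w_\pi/R.$$

Let $\tilde F=e^{S_{J^*}}$. When $\kappa_\pi>0$ we have $\tilde F=(1+O(1/R))e^s$ on $A^+_{J+1}$. Integrate over $z$ and sum over good paths. By (5.6) and (5.8),
$$\mathbb E\Big[1_{\rm good}\,e^{-\lambda m(t)}\eta^{-2}\iint_{A_{J+1}^+}|F-\tilde F|^\lambda\Big]\ll R^{-1/2}.\tag{5.13}$$

**Step 5: conclusion.** Define $u_\pi(h)=1_{A_{J+1}}(h)e^{s(\eta+ih)-m(t)}$, a function of the path alone. On good paths, (5.4) and (5.8) give
$$\|u_\pi-1_{A_{J+1}}e^{-m(t)}\tilde F(\eta+i\,\cdot)\|\ll R^{-3/4}.$$
Now apply (5.4) to (5.12) and (5.13). Under both laws, $\|e^{-m(t)}F(\eta+i\,\cdot)-u_\pi\|\to0$ in probability as $T\to\infty$ and then $R\to\infty$. By Step 2, the two paths can be coupled to agree with probability $1-O(1/R)$. Letting $R\to\infty$ slowly with $T$ completes the proof. ∎

## 6. Inverting partition functions, and Theorem C

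Fix $K$ and let $\log X\le KL/n^{7/2}$. Let
$$S(h)=\sum_{p^l\le X}c_{p,l}U_p^lp^{-ilh},\qquad|c_{p,l}|\le p^{-l/2}.$$
A *form* is $\ell=\sum_{i\le K}\beta_i\Re S(h_i)$, with $|\beta_i|\le K$ and $|h_i|\le L^K$. A *ratio* is $N/Z$, where
$$Z=\int e^\ell d\nu,\qquad N=\int\Psi e^\ell d\nu.$$
Here $\nu$ is a deterministic finite positive measure on the parameters, and $\Psi$ is a deterministic function of them with $|\Psi|\le1$. A product of ratios is a ratio, with a larger $K$.

By (2.1), the moments of $S(h)$ of order at most $n^{3.4}$ obey subgaussian bounds with parameter $O(n)$ under both laws. The derivative $S'$ costs a further factor $L$. Applying $\sup|G|\le\int|G|+\int|G'|$ to $G=S^{2k}$ with $k\asymp y^2/n$ gives, under both laws,
$$\mathbb P\Big(\sup_{|h|\le L^K}|S(h)|>y\Big)\ll L^Ce^{-cy^2/n}\qquad(n\le y\le n^2).\tag{6.1}$$

**Proposition 6.1.** *Let $d=\lceil n^{3.3}\rceil$. For every ratio there is a polynomial $P$ in the same primes, of height at most $X^{2d}$, such that $\|N/Z-P\|_2\ll_K\exp(-cn^{1.1})$ under both laws. In particular, the two expectations of $N/Z$ differ by $O_K(\exp(-cn^{1.1}))$.*

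*Proof.* Normalize $\nu$ to have mass $1$. By Jensen's inequality, every fixed positive or negative Haar moment of $Z$ is at most $e^{O(n)}$. Put $k=\lceil n^{1.1}\rceil$ and $A=n^{1.05}$.

**Fourier decay of $1/Z$.** Let $(\xi_p)$ be signs. Substitute $U_pe^{iu\xi_p}$ for $U_p$ and $\overline{U_p}e^{-iu\xi_p}$ for $\overline{U_p}$. This gives entire functions $\ell(u)$ and $Z(u)$.

Let $\Lambda_\ell$ be $1$ plus the mean of $|\ell(u)|$ on $|u|=1/10$. Hoeffding's lemma gives $\|\Lambda_\ell\|_{r,\rm H}\ll\sqrt{rn}$ for all $r\ge1$. We have $|\ell(u)-\ell(0)|\le1$ for $|u|\le c/\Lambda_\ell$. So the $i$th Taylor coefficient of $e^{\ell(u)-\ell(0)}$ is at most $(C\Lambda_\ell)^i$ in modulus. Put
$$\Gamma^k=Z^{-1}\int(C\Lambda_\ell)^ke^\ell d\nu.$$
For $i\le k$, the $i$th coefficient of $Z(u)/Z(0)$ is at most $\Gamma^i$ by Jensen's inequality. The $i$th coefficient of its reciprocal is then at most $(2\Gamma)^i$. Hölder's inequality yields
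$$\big\|\partial_u^k(1/Z)|_{u=0}\big\|_{2,\rm H}^2\le(k!)^2e^{Cn}(Ckn)^k.$$
The left side equals $\sum_\alpha|\widehat{1/Z}(\alpha)|^2(\alpha\cdot\xi)^{2k}$, summed over integer vectors $\alpha=(\alpha_p)$.

Average over independent uniform signs. In convex order, $\alpha_p\xi_p$ dominates a sum of $|\alpha_p|$ independent signs. So for $|\alpha|_1>d$,
$$\mathbb E(\alpha\cdot\xi)^{2k}\ge\binom dk\frac{(2k)!}{2^k}\ge(ckd)^k.$$
Let $q$ be the part of the Fourier series of $1/Z$ with $|\alpha|_1\le d$. Then
$$\|q-1/Z\|_{2,\rm H}^2\le e^{Cn}(Ck^2n/d)^k\le e^{-k}.\tag{6.2}$$
The Poisson operator of radius $3^{-1/2}$ on the circle is a contraction from $L^2$ to $L^4$ [W], and this tensorizes. With (2.1), it gives $\|q\|_4\ll3^{d/2}e^{Cn}$ under both laws.

**A bounded substitute for the exponential.** Write $\exp(A\arcsin u)=\sum b_iu^i$. The $b_i$ are nonnegative and sum to $e^{\pi A/2}$. Put
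$$\varphi(y)=\Big(\sum_{i\le k}b_i\sin^i(y/2A)\Big)^2\ge0.$$
This is a combination of exponentials $e^{ivy}$ with $|v|\le k/A$, whose coefficients have total modulus at most $e^{\pi A}$. For $|y|\le A$ we have $|\varphi(y)-e^y|\le e^{4A}2^{-k}$.

Define $Z^\flat$ and $N^\flat$ by replacing $e^\ell$ with $\varphi(\ell)$. Then $|N^\flat|\le Z^\flat\le e^{\pi A}$. By (6.1), all forms are bounded by $A$ except with probability $O(e^{-ck})$. Since $A=o(k)$,
$$\|Z^\flat/Z-1\|_{2,\rm H}\ll e^{-ck},\qquad\|N^\flat/Z^\flat-N/Z\|_2\ll e^{-ck}.\tag{6.3}$$
The second bound holds under both laws, with the convention $0/0=0$.

Replace each $e^{iv\ell}$ by its Taylor polynomial of degree $d-1$. This gives polynomials $\tilde Z$ and $\tilde N$ of height at most $X^d$. Under both laws, they differ from $Z^\flat$ and $N^\flat$ in $L^4$ by
$$\ll e^{\pi A}(Cn^{1.1}/d)^{d/2}\ll n^{-d}.$$
These errors remain negligible in $L^2$ after multiplication by $q$.

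**Transfer.** By (6.2) and (6.3), $\|\tilde Zq-1\|_{2,\rm H}\ll e^{-ck}$. But $\tilde Zq-1$ is a polynomial of height $T^{o(1)}$. By (2.1), the same bound holds under $\mathbb P_{\rm ar}$. So $\|Z^\flat q-1\|_2\ll e^{-ck}$ under both laws. Finally,
$$|N^\flat q-N^\flat/Z^\flat|\le|Z^\flat q-1|.$$
With (6.3), this shows that $P=\tilde Nq$ works. ∎

**Proof of Theorem C.** The Euler field of [O1] is $\Re S$ with $c_{p,l}=p^{-l(1/2+\eta)}/l$, and its cutoff satisfies $\log X\le L/n^{7/2}$. The Gibbs average of a function bounded by $1$ of a fixed number of sampled positions is a ratio. By Proposition 6.1, the annealed Euler and Haar sampling laws are $o(1)$ apart in total variation, for every $\theta>-1$ and $\beta>0$. Their overlap kernels differ uniformly by $o(1)$ [O1, Lemma 4.3].

For the Haar field, all three conjectured statements hold for every $\theta>-1$ and $\beta>0$ [O2, Proposition 3.1]. They therefore hold for the Euler field. For every $\theta>-1$, [O1, Theorem 2.6] gives the same two comparisons between the Euler field and $\log|\zeta|$. This completes the proof. ∎

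## 7. Proof of Theorem B

It suffices to test against a smooth $f>0$ on $[0,1]$. Put $\delta=n^{-2}$. Choose $j$ with $L/n^6\le2^j<2L/n^6$, and put $X=\exp(2^j)$. Call an integer *smooth* if all its prime factors are at most $X$, and *rough* if all exceed $X$. As in [H], we separate the two parts:
$$A(h)=\sum_{\substack{a\le T^{\delta/2}\\ a\text{ smooth}}}\frac{U_a}{a^{1/2+ih}},\qquad B(h)=\sum_{\substack{b\le T^{1/2-\delta}\\ b\text{ rough}}}\frac{U_b}{b^{1/2+ih}}.$$
Let $E(h)=e^{S_j(ih)}$, and put
$$H_0=\mathbb E_{\rm H}|E|^2\asymp\log X,\quad H_1=\mathbb E_{\rm H}|B|^2,\quad\nu=|E|^2/H_0,\quad\varrho=|B|^2/H_1-1.$$

Truncating $S_j$ to prime powers at most $X^3$ changes it uniformly by $O(X^{-1/2})$. So Proposition 6.1 applies to $S_j$, and gives polynomials of height at most $T^{\delta/2}$. We may multiply these by $\varrho$ and still use (2.1), with $Y^2/T\le T^{-\delta}$. Also $\|\varrho\|_2\ll L^{O(1)}$ under both laws.

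**Step 1: factorization.** Rankin's trick gives $\|E-A\|_{2,\rm H}\ll e^{-cn^4}$. The product $AB$ is a subsum of $\sum_{l\le\sqrt T/3}U_ll^{-1/2-ih}$. Each omitted integer either exceeds $T^{1/2-\delta}$ or has smooth part above $T^{\delta/2}$. So the omitted integers have reciprocal sum $O(\delta L)$. In particular,
$$H_0H_1=L/2+O(\delta L),\qquad H_1\ll n^6.$$

Let $\vartheta$ be the Riemann–Siegel phase, evaluated at $\tau+h$. The approximate functional equation and the mean value theorem give
$$\mathbb E_{\rm ar}\big|e^{i\vartheta}\zeta(\tfrac12+i\tau+ih)-2\Re(e^{i\vartheta}AB)\big|^2\ll\delta L.$$
Hence
$$\int f|\zeta|^2=2\int f|AB|^2+2\Re\int fe^{2i\vartheta}(AB)^2+O_{\mathbb P}(L/n).$$

In the last integral, cut $f$ off smoothly within $1/n$ of the endpoints, at a cost $O_{\mathbb P}(L/n)$. The function $e^{2i\vartheta-ihL}$ has bounded derivatives in $h$. The polynomial $(AB)^2$ has length at most $T^{1-\delta}$, and its coefficients are bounded by the divisor function. So every frequency of $e^{ihL}(AB)^2$ is at least $\delta L$. Three integrations by parts and the mean value theorem bound the expected modulus of the integral by $O(n^3L^2(\delta L)^{-3})=o(1)$.

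We can also replace $A$ by $E$. Let $\tilde E$ be the Taylor polynomial of degree $\lceil n^2\rceil$ of the exponential of the truncated $S_j$. It is within $O(e^{-n^2})$ of $E$ in Haar $L^2$. By (6.1), it is also uniformly within $O(e^{-n^2})$ of $E$ with arithmetic probability $1-o(1)$. Apply (2.1) to $(\tilde E-A)B$. We obtain
$$\frac{\sqrt n}L\int f|\zeta|^2=(1+O(\delta))\sqrt n\int f\nu(1+\varrho)+o_{\mathbb P}(1).\tag{7.1}$$

**Step 2: a variance bound.** Extracting greatest common divisors gives
$$\varrho(h)=\sum_{(u,v)=1,\ uv>1}c_{u,v}\frac{U_u\overline{U_v}}{\sqrt{uv}}\Big(\frac uv\Big)^{-ih},\qquad0\le c_{u,v}\le1,$$
where $u$ and $v$ are rough and at most $T^{1/2-\delta}$.

By the upper bound sieve, the rough integers $u>1$ in any interval $[x,ex]$ have reciprocal sum $O(1/\log X)$. For $g$ supported in $[0,1]$, the Sobolev inequality and Plancherel's theorem give $\sum_{l\in\mathbb Z}\sup_{[l,l+1]}|\hat g|^2\ll\int|g|^2$. Summing first over the larger of $u$ and $v$, we find
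$$\mathbb E_{\rm H}\Big|\int g\varrho\Big|^2\le\sum_{u,v}\frac{|\hat g(\log(u/v))|^2}{uv}\ll\frac{H_1}{\log X}\int|g|^2.\tag{7.2}$$

**Step 3: the rough part averages out.** We show that, under $\mathbb P_{\rm ar}$,
$$\int f\nu\varrho=O_{\mathbb P}(1/n).\tag{7.3}$$
Put $M=n^{-10}\log X$, and split $\nu=\nu_1+\nu_2$ with $\nu_1=\nu/(1+\nu/M)$.

For each $h$, $\nu_1(h)/M$ is a ratio. Replace it by its polynomial from Proposition 6.1, whose construction is continuous in $h$. By Cauchy–Schwarz, the error in $\int f\nu_1\varrho$ is negligible. Now apply (2.1), and then (7.2) conditionally on the primes up to $X$. Since $\mathbb E_{\rm H}\nu_1^2\le M$, the resulting mean square is $\ll H_1M/\log X\ll n^{-4}$. So $\int f\nu_1\varrho=O_{\mathbb P}(n^{-2})$.

Next, $0\le\nu_2\le v:=\nu(\nu/M)^{1/20}$. Put $W=\int_0^1v$. With $\lambda=21/10$,
$$v\asymp n^{1/2-3\lambda/4}\,2^je^{\lambda(\Re S_j-m(j\log2))}.$$
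By Lemma 3.2(a), $nW$ is tight under $\mathbb P_{\rm H}$. Since $1/(1+\varepsilon nW)$ is a ratio for every $\varepsilon>0$, $nW$ is also tight under $\mathbb P_{\rm ar}$.

By (6.1), there is a constant $C$ such that $\sup v\le L^C$ with probability $1-o(1)$. The function
$$G(h)=\frac{v(h)}{(1+nW)(1+L^{-C}v(h))}$$
is $L^C$ times a ratio. Proposition 6.1, (2.1) and Haar independence give
$$\mathbb E_{\rm ar}\int G(1+\varrho)=\mathbb E_{\rm H}\int G+O(1/L)\ll1/n.$$
Since $1+\varrho\ge0$, it follows that $\int v(1+\varrho)=O_{\mathbb P}(1/n)$. Together with $W=O_{\mathbb P}(1/n)$, this proves (7.3).

**Step 4: the limit.** The powers of $(1+\sqrt n\int f\nu)^{-1}$ are ratios. So the moments of this variable, which takes values in $[0,1]$, agree asymptotically under the two laws. By (7.1) and (7.3), it remains to show that $\sqrt n\int f\nu\to\mu(f)$ in law under $\mathbb P_{\rm H}$.

Take $\eta=1/L$, so that $t=n$. Put $B'=(Fe^{-S_j})(\eta+ih)$, and define $H_1'$ and $\varrho'$ from $B'$ as before. Then
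$$2\eta H_0H_1'=1+O(n^{-6}),\qquad\mathbb E_{\rm H}|e^{S_j(\eta+ih)}-E(h)|^2\ll n^{-12}H_0.$$
The function $\varrho'$ has the expansion of Step 2 over all rough $u,v$, with $c_{u,v}=(uv)^{-\eta}$. So it satisfies (7.2) with $H_1'$ in place of $H_1$, which controls $\int f\nu_1\varrho'$. Given the primes up to $X$, the conditional mean of $\int\nu_2(1+\varrho')$ is at most $W$. Therefore
$$2\eta\sqrt t\int f|F(\eta+ih)|^2dh=(1+o(1))\sqrt n\int f\nu+o_{\mathbb P}(1).$$
The left side converges in law to $\mu(f)$ by Proposition 3.3. This proves Theorem B. It also identifies $\mu$ with the limit of the normalized truncated Euler products in [SW]. ∎
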